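\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jk}{\langle k\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Inviscid Boussinesq system with a rough transport noise]{Global well-posedness of the inviscid Boussinesq system with a rough transport noise}
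\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional Boussinesq system, without viscosity and without diffusion, in which the temperature solves the rough transport equation
\[
\partial_t\theta+u\cdot\nabla\theta+\dot X\cdot\nabla\theta=0
\]
and $X$ is a fractional Brownian motion of Hurst parameter $H\le 1/2$ and of arbitrarily small intensity. This noise is constant in space and dissipates nothing. We prove that it restores global well-posedness with probability one. Regular solutions do not blow up, the vorticity stays bounded even for discontinuous temperatures, and admissible weak solutions are unique. The Brownian motion is included, and the bound on the vorticity fails for every $H>1/2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the system
\begin{equation}\label{eq:B}
\begin{cases}
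\partial_t u+u\cdot\nabla u+\nabla\pi=\theta e_2+f,\qquad \dv u=0,\\
\partial_t\theta+u\cdot\nabla\theta+\dot X\cdot\nabla\theta=g,
\end{cases}
\end{equation}
on $D=\RR^2$ or $D=\TT^2$. Here $X:[0,T]\to\RR^2$ is a continuous path with $X_0=0$, and $f,g$ are smooth forces, possibly zero. The second line is the rough transport equation of Catellier \cite{Cat}. Its drift is no longer given: it is the velocity of a perfect fluid which $\theta$ sets in motion by buoyancy. The vorticity $\omega=\partial_1u^2-\partial_2u^1$ solves
\begin{equation}\label{eq:vort}
\partial_t\omega+u\cdot\nabla\omega=\partial_1\theta+\curl f .
\end{equation}
The system has no dissipation. If $g=0$, a smooth temperature is a rearrangement of its initial value, whatever the path $X$.

When $X=0$, \eqref{eq:B} is the inviscid Boussinesq system, the standard model for the axisymmetric Euler equations with swirl. Its regular solutions can blow up. This was shown by Elgindi and Pasqualotto \cite{EP} for $C^{1,\beta}$ data in the plane, by Chen and Hou \cite{CH} for smooth data in the presence of a wall, and by Alp\"oge and Buckmaster \cite{AB} with smooth forces. Uniqueness fails as well: for a heavy fluid at rest above a light one in a box, Gebhard and Kolumb\'an \cite{GK} construct infinitely many admissible weak solutions. Global well-posedness holds if a thermal diffusion is added \cite{Chae,DP,HKR}.

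Flandoli, Gubinelli and Priola \cite{FGP} discovered that the term $\dot X\cdot\nabla$, with $X$ a Brownian motion, restores uniqueness for the linear transport equation. They also identified the obstacle to using this in fluid dynamics. The drift of a nonlinear equation depends on the noise and may travel with it, as $b_0(x-X_t)$ does, and then nothing is gained. For the Burgers and Euler equations this noise is only a change of frame. Building on \cite{CG}, Catellier \cite{Cat} treated fractional Brownian motions and a class of random drifts which do not depend on time. Duboscq and R\'eveillac \cite{DR} treated random functions with Malliavin regularity. For deterministic drifts the theory is now very precise, see \cite{GG,BLM,HR}.

The noises known to help nonlinear fluid equations are more elaborate. Transport noises with many modes and a large intensity, chosen according to the size of the data, control blow-up in the Navier--Stokes equations with high probability \cite{FL,Agr}; see \cite{JR} for pseudo-transport noises. A spatially rough Kraichnan noise gives uniqueness for two-dimensional Euler equations with unbounded vorticity \cite{CM}. Superlinear It\^o noises prevent blow-up but are not conservative \cite{BMX}. For the inviscid and non-diffusive Boussinesq system with transport noise, local existence and a continuation criterion are proved in \cite{AOB}.

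We show that the original noise of \cite{FGP,Cat}, of any positive intensity, is enough for \eqref{eq:B}. We use the following classes of solutions.

\begin{definition}[Definition \ref{def:sol} below]
A \emph{weak solution} is a pair $(u,\theta)$, bounded in $L^2\cap L^\infty$, which solves \eqref{eq:B} in the sense of distributions, the second equation being read in the frame moving with $X$. It is \emph{admissible} if it satisfies the energy inequality. It is a \emph{Yudovich solution} if $\omega$ is bounded in $L^2\cap L^\infty$.
\end{definition}

The main result gathers Theorems \ref{thm:exist}, \ref{thm:pathwise} and \ref{thm:unique}.

\begin{theorem}\label{thm:main}
Let $X=\sigma B^H$, where $\sigma>0$ and $B^H$ is a planar fractional Brownian motion of Hurst parameter $H\in(0,1/2]$. Let $T>0$, let $u_0\in L^2$ be divergence free, and let $\omega_0,\theta_0\in L^2\cap L^\infty$. If $H=1/2$, assume also that $\theta_0\in W^{\eps,2}$ for some $\eps>0$.
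\begin{enumerate}
\item (Existence) The system \eqref{eq:B} has a Yudovich solution on $[0,T]$ which is adapted to $X$.
\item (Uniqueness) Every adapted admissible weak solution with the same data coincides with it almost surely. If $H<1/3$, then for almost every path it is the only admissible weak solution, adapted or not.
\item (No blow-up) Let $0<\beta<1$. If $\omega_0\in C^\beta$, then almost surely $\nabla u$ is bounded on $[0,T]\times D$. If $u_0,\theta_0\in C^{n,\beta}$ with $n\ge1$, or $u_0,\theta_0\in W^{s,2}$ with $s>2$, then almost surely the solution is bounded in the same space on $[0,T]$.
\end{enumerate}
\end{theorem}

Since $T$ is arbitrary, the solution is global. Part (3) covers the regularity classes in which blow-up occurs in \cite{EP,AB}. Indicator functions of bounded sets of finite perimeter belong to $W^{\eps,2}$ for $\eps<1/2$, so parts (1) and (2) cover sharp interfaces for all $H\le1/2$. For instance, consider on $\TT^2$ a fluid at rest with a horizontally layered temperature $\theta_0=\pm1$ of zero mean, finitely many layers, and no forces. Its only adapted admissible evolution is to remain at rest, and mixing solutions such as those of \cite{GK} do not exist. To our knowledge, this is the first inviscid fluid equation for which a spatially constant transport noise is shown to prevent blow-up and to restore uniqueness.

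The theorem has the following limits. The noise acts on the temperature only, since the same translation in both equations would be a change of frame. The null sets depend on the data, and domains with walls are not treated. For $H>1/2$ the bound on the vorticity behind part (1) is false (Appendix \ref{app}), and we do not know whether smooth solutions blow up.

The proof rests on a separation of time scales. The fluid velocity is random, but it is slow. At wavelength $1/\lambda$ it changes in a time of order $1/\lambda$, whereas the noise crosses this wavelength in the time $\lambda^{-1/H}$. Hence the fluid cannot follow the noise, and the obstacle of \cite{FGP} does not arise. Averaging then acts on the buoyancy seen by a fluid particle. The resulting bound on $\omega$ in $L^p$ is \emph{linear} in $\|u\|_\infty$, and therefore global. In the borderline case $H=1/2$ a second averaging is needed to reach $L^\infty$. It acts on the velocity gradient seen by a temperature particle.

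Several ideas are borrowed. Lemma \ref{lem:avg} is a martingale decomposition in the line of Davie \cite{Dav} and L\^e \cite{Le}. The identity \eqref{eq:ito} is the It\^o--Tanaka trick of \cite{FGP}, and its corrector plays the role of the good unknown of Hmidi, Keraani and Rousset \cite{HKR}. The use of Young integration for the linearized flow comes from \cite{CG,GG}. Restarting the flow on short intervals is familiar from \cite{Dav,Sha}. The uniqueness proof combines Yudovich's argument \cite{Yud}, a negative norm on the temperature as in \cite{LLT}, and an integration by parts in time of the kind used for modulated dispersion \cite{GLLO}.

Section \ref{sec:prelim} contains the notation and two averaging lemmas. In Section \ref{sec:exist} we define solutions, study the transport equation with an adapted drift, and construct global smooth solutions. In Section \ref{sec:unique} we prove uniqueness and complete the construction for non-smooth data.

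\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and functional spaces}

We fix $T>0$ and deterministic forces $f,g\in C_c^\infty([0,T]\times D)$. Functions on $\TT^2=(\RR/2\pi\mathbb Z)^2$ are seen as periodic functions on $\RR^2$. For a function $\zeta$ of $(t,x)$ we write
\[
\zeta_t=\zeta(t,\cdot),\qquad \tilde\zeta_t(x)=\zeta_t(x+X_t).
\]
The norm of $L^p(D)$ is $\|\cdot\|_p$. We set $W^s=W^{s,2}(D)$ and $W^\infty=\bigcap_sW^s$. The H\"older spaces $C^\alpha$ and $C^{n,\beta}$ consist of bounded functions. The Leray projector is $\Pi$, and $\jk=(1+|k|^2)^{1/2}$. The measure $\mathrm dk$ on frequencies is the one in Parseval's identity, so it is a multiple of the counting measure when $D=\TT^2$.

Let $\chi$ be smooth and radial, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$. Let $S_\mu$ be the Fourier multiplier with symbol $\chi(k/\mu)$. The letter $\lambda$ runs over $\{1,2,4,\dots\}$, and we set $P_1=S_1$ and $P_\lambda=S_\lambda-S_{\lambda/2}$ for $\lambda\ge2$. We use Bernstein's inequalities freely. For a divergence free $u$ with vorticity $\omega$ we have the classical bounds
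\begin{equation}\label{eq:BS}
\begin{gathered}
\|\nabla u\|_p\le Cp\|\omega\|_p\quad(2\le p<\infty),\qquad
\|u\|_{C^{1-2/p}}\lesssim_p\|u\|_2+\|\omega\|_p\quad(2<p<\infty),\\
\|\nabla u\|_\infty\lesssim_\beta\|u\|_2+\|\omega\|_{C^\beta},
\end{gathered}
\end{equation}
and $u$ is log-Lipschitz with a constant $\lesssim\|u\|_2+\|\omega\|_\infty$; see \cite[Chapters 2 and 7]{BCD}.

\subsection{Irregular paths and averaging along the fractional Brownian motion}

Following \cite{CG}, a path $X$ is \emph{$\rho$-irregular} if, for some $\gamma>1/2$ and $C>0$,
\[
\Big|\int_s^te^{ik\cdot X_r}\dd r\Big|\le C\jk^{-\rho}|t-s|^\gamma\qquad(k\in\RR^2,\ 0\le s\le t\le T).
\]
By \cite{CG}, almost every path of $B^H$ is $\rho$-irregular for every $\rho<1/(2H)$.

We work on a space $(\Omega,\cF,(\cF_t),\PP)$ satisfying the usual conditions. We assume that $B^H_t=\int_0^tK_H(t,r)\dd B_r$, where $K_H$ is the usual Volterra kernel and $B$ is an $(\cF_t)$-Brownian motion. The filtration may be larger than that of $B^H$. Let $X=\sigma B^H$ and let $\varsigma$ be a stopping time. On $\{\varsigma\le t\}$, the law of $X_t$ given $\cF_\varsigma$ is Gaussian with covariance $v(\varsigma,t)\mathrm{Id}$, where, by local nondeterminism \cite[Lemma 7.1]{Pitt},
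\begin{equation}\label{eq:lnd}
v(s,t)=\sigma^2\int_s^tK_H(t,r)^2\dd r\ge c\,(t-s)^{2H}.
\end{equation}

The first lemma averages random fields which vary slowly in time. Let $E$ be a Euclidean space or $L^p(D)$ with $2\le p<\infty$. For $G:\RR^2\to E$ put $|G|_E=\sup_z\|G(z)\|_E$.

\begin{lemma}\label{lem:avg}
Let $H\in(0,1)$, $X=\sigma B^H$, $\lambda\ge2$, $h=\lambda^{-1/H}$ and $0\le s<s'\le T$. Let $(F_r)_{r\in[s,s']}$ be an adapted family of continuous maps $\RR^2\to E$ with spectrum in $\{\lambda/2\le|k|\le2\lambda\}$. Assume that
\[
|F_r|_E\le a,\qquad |F_t-F_r|_E\le\int_r^t\ell_q\dd q\qquad(s\le r\le t\le s'),
\]
for a constant $a$ and an integrable process $\ell$. Then there is a random variable $\xi$ such that, for all $t\in[s,s']$ and $m\ge1$,
\[
\Big\|\int_s^tF_r(X_r)\dd r\Big\|_E\le\xi+Ch\int_s^t\ell_r\dd r,\qquad
\|\xi\|_{L^m(\Omega)}\le C\sqrt m\,a\sqrt{h(s'-s)} .
\]
The constant $C$ depends only on $H$, $\sigma$ and $E$.
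\end{lemma}

\begin{proof}
If $s'-s\le h$, take $\xi=a(s'-s)$. Otherwise let $t_i=s+ih$ for $0\le i\le N=\lfloor(s'-s)/h\rfloor$. For an $\cF_{t_i}$-measurable map $G$ with spectrum in the annulus, set
\[
Q_iG=\int_{t_i}^{s'}\EE[G(X_r)\mid\cF_{t_i}]\dd r
=\int_{t_i}^{s'}\big(e^{v(t_i,r)\Delta/2}G\big)\big(\EE[X_r\mid\cF_{t_i}]\big)\dd r .
\]
On the annulus, $e^{v\Delta/2}$ acts as the convolution with a kernel of $L^1$ norm at most $Ce^{-c\lambda^2v}$ \cite[Lemma 2.4]{BCD}. By \eqref{eq:lnd},
\[
\|Q_iG\|_E\le C|G|_E\int_0^\infty e^{-c\lambda^2r^{2H}}\dd r\le Ch|G|_E .
\]
The variables
\[
d_i=\int_{t_i}^{t_{i+1}}F_{t_i}(X_r)\dd r+Q_{i+1}F_{t_i}-Q_iF_{t_i}
\]
are $\cF_{t_{i+1}}$-measurable and satisfy $\EE[d_i\mid\cF_{t_i}]=0$ and $\|d_i\|_E\le Cah$. Telescoping gives
\begin{align*}
\int_s^{t_j}F_r(X_r)\dd r={}&\sum_{i<j}d_i+Q_0F_{t_0}-Q_jF_{t_j}\\
&+\sum_{i<j}\Big(\int_{t_i}^{t_{i+1}}(F_r-F_{t_i})(X_r)\dd r+Q_{i+1}(F_{t_{i+1}}-F_{t_i})\Big).
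\end{align*}
The last sum has norm at most $Ch\int_s^{t_j}\ell$. The two boundary terms, and the integral from $t_j$ to $t\in[t_j,t_j+h]$, are $O(ah)$. We may thus take $\xi=Cah+\max_{j\le N}\|\sum_{i<j}d_i\|_E$. The Azuma inequality holds in $E$ \cite[Theorem 3.5]{Pin}: the maximum exceeds $x$ with probability at most $2\exp(-cx^2/(Na^2h^2))$. Since $h^2\le Nh^2\le h(s'-s)$, the moment bound follows.
\end{proof}

The second lemma concerns a single frequency.

\begin{lemma}\label{lem:mode}
Let $k\in\RR^2$ and let $Z:[0,T]\to\mathbb C$ be absolutely continuous.
\begin{enumerate}
\item If $X$ is $\rho$-irregular with $\rho\ge3/2$, then for all $t\le T$
\[
\Big|\int_0^te^{-ik\cdot X_r}Z_r\dd r\Big|\lesssim\jk^{-2}\Big(|Z_0|+\int_0^t\big(\jk|Z_r|+|\dot Z_r|\big)\dd r\Big).
\]
\item If $X=\sigma B^H$ with $H\le1/2$, $Z$ is adapted and $\tau\le T$ is a stopping time, then, whenever the right-hand side is finite,
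\[
\Big|\EE\int_0^\tau e^{-ik\cdot X_r}Z_r\dd r\Big|\lesssim\jk^{-2}\,\EE\Big(|Z_0|+\int_0^\tau|\dot Z_r|\dd r\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $h=\jk^{-1}$. On an interval $J$ of length at most $h$, an integration by parts bounds the integral by $C\jk^{-2}(\sup_J|Z|+\int_J|\dot Z|)$. If $t\le h$, use $\sup_{[0,t]}|Z|\le|Z_0|+\int_0^t|\dot Z|$. Otherwise cut $[0,t]$ into intervals of length between $h/2$ and $h$, and use $\sup_J|Z|\le\int_J(2h^{-1}|Z|+|\dot Z|)$.

(2) For a stopping time $\varsigma\le T$, \eqref{eq:lnd} and $H\le1/2$ give
\[
\Big|\EE\Big[\int_\varsigma^Te^{-ik\cdot X_r}\dd r\Bigm|\cF_\varsigma\Big]\Big|\le\int_0^Te^{-c|k|^2r^{2H}}\dd r\lesssim\jk^{-2}.
\]
Put $G_s=\int_s^{s\vee\tau}e^{-ik\cdot X_r}\dd r$. The choices $\varsigma=s$ and $\varsigma=s\vee\tau$ show that $|\EE[G_s\mid\cF_s]|\lesssim\jk^{-2}$. It remains to take the expectation in
\[
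\int_0^\tau e^{-ik\cdot X_r}Z_r\dd r=Z_0G_0+\int_0^T\mathbf 1_{s<\tau}\dot Z_sG_s\dd s.\qedhere
\]
\end{proof}

\section{Rough Boussinesq system, existence}\label{sec:exist}

\begin{definition}\label{def:sol}
Let $X$ be a continuous path with $X_0=0$. A \emph{weak solution} of \eqref{eq:B} is a pair $(u,\theta)\in L^\infty([0,T];L^2\cap L^\infty)$ such that $\dv u=0$ and, for all $t$, in $W^{-1}$,
\[
u_t=u_0+\int_0^t\Pi\big(\theta_re_2+f_r-\dv(u_r\otimes u_r)\big)\dd r,\qquad
\tilde\theta_t=\theta_0+\int_0^t\big(\tilde g_r-\dv(\tilde u_r\tilde\theta_r)\big)\dd r .
\]
It is \emph{admissible} if for all $t$
\begin{equation}\label{eq:energy}
\|u_t\|_2^2\le\|u_0\|_2^2+2\int_0^t\langle u_r,\theta_re_2+f_r\rangle\dd r .
\end{equation}
It is a \emph{Yudovich solution} if $\omega\in L^\infty([0,T];L^2\cap L^\infty)$. When $X$ is random, an \emph{adapted} solution is an adapted process which has these properties almost surely.
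\end{definition}

Weak solutions are weakly continuous in $L^2$. A Yudovich solution has $u\in L^\infty W^1$ and $\partial_tu\in L^\infty L^2$, so it satisfies \eqref{eq:energy} with equality.

\begin{remark}
Let $X$ be $\gamma$-H\"older with $1/3<\gamma\le1/2$, and let $\varphi$ be a test function. Expanding $\theta_t(\varphi)=\langle\tilde\theta_t,\varphi(\cdot+X_t)\rangle$ gives
\begin{align*}
\theta_t(\varphi)-\theta_s(\varphi)={}&\int_s^t\big(\theta_r(u_r\cdot\nabla\varphi)+g_r(\varphi)\big)\dd r+\theta_s(\nabla\varphi)\cdot(X_t-X_s)\\
&+\tfrac12\theta_s(\nabla^2\varphi):(X_t-X_s)^{\otimes2}+O(|t-s|^{3\gamma}).
\end{align*}
So $\theta$ is a weak controlled solution in the sense of \cite{Cat}. For a Brownian motion and adapted solutions, It\^o's formula identifies Definition \ref{def:sol} with the Stratonovich formulation of \cite{FGP}.
\end{remark}

The local theory is the same as without noise.

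\begin{proposition}\label{prop:local}
Let $u_0,\theta_0\in W^\infty$ with $\dv u_0=0$, and let $X$ be continuous. There is a unique maximal solution such that $(u,\tilde\theta)$ is $C^1$ in time with values in $W^\infty$, and it is adapted if $X$ is. As long as $\int_0^t\|\nabla u_r\|_\infty\dd r\le R$, the solution can be continued. Its norm in $W^s$ ($s>2$), or in $L^2\cap C^{n,\beta}$ ($n\ge1$), is then bounded in terms of $R$, $T$, the forces and the same norm of the data, uniformly in $X$.
\end{proposition}

For $X=0$ this is classical \cite{CN,CKN}. In the system for $(u,\tilde\theta)$, the path enters only through the translations by $\pm X_t$ in the coupling terms. These are isometries of all the spaces involved, so the same proofs apply. Indeed, if $\|\cdot\|$ is one of the above norms, the usual commutator estimates give, in integrated form,
\[
\frac{\mathrm d}{\mathrm dt}\big(\|u\|+\|\theta\|\big)\lesssim\big(1+\|\nabla u\|_\infty+\|\nabla\theta\|_\infty\big)\big(1+\|u\|+\|\theta\|\big),
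\]
and $\|\nabla\theta_t\|_\infty\lesssim e^R(1+\|\nabla\theta_0\|_\infty)$ along characteristics. Adaptedness holds because the solution on $[0,t]$ depends continuously on $X|_{[0,t]}$.

In the rest of this section $X=\sigma B^H$ with $H\le1/2$. We fix $\eps\in(0,1]$ and a number $A$ such that
\begin{equation}\label{eq:A}
\|u_0\|_2+\|\omega_0\|_2+\|\omega_0\|_\infty+\|\theta_0\|_2+\|\theta_0\|_\infty\le A,\qquad\text{and}\quad\|\theta_0\|_{W^\eps}\le A\ \text{ if }H=\tfrac12 .
\end{equation}
Constants may depend on $A,\eps,T,H,\sigma,f,g$ and on the exponents in use. They do not depend on higher norms of the data unless this is said.

\begin{theorem}\label{thm:smooth}
Let $u_0,\theta_0\in W^\infty$ satisfy \eqref{eq:A}. Almost surely the solution of Proposition \ref{prop:local} exists on $[0,T]$. For every $\delta>0$ there is $L$, depending on the data only through $A$, such that
\[
\PP\Big(\sup_{t\le T}\big(\|\omega_t\|_2+\|\omega_t\|_\infty\big)>L\Big)\le\delta .
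\]
The same holds for $\sup_{t\le T}\|\nabla u_t\|_\infty$, with $L$ depending also on $\beta$ and on a bound for $\|\omega_0\|_{C^\beta}$.
\end{theorem}

\begin{theorem}\label{thm:exist}
Under \eqref{eq:A} there is a Yudovich solution adapted to $X$. It has the regularity stated in Theorem \ref{thm:main}(3).
\end{theorem}

Theorem \ref{thm:smooth} is proved in this section. Theorem \ref{thm:exist} also needs a stability estimate, and is proved in Subsection \ref{sub:rough}.

\subsection{Transport by an adapted drift}

In this subsection and the next two, $b$ is a given adapted, divergence free vector field. It is bounded and Lipschitz in time with values in each $W^s$, with deterministic bounds which will not enter the constants. We use two measure preserving flows,
\[
\Phi_{s,t}(x)=x+\int_s^tb_r(\Phi_{s,r}(x))\dd r,\qquad
\Psi_t(x)=x+\int_0^tb_r(\Psi_r(x))\dd r+X_t .
\]
The first one carries the fluid and the second one carries the temperature. Let $\theta_0\in W^\infty$ satisfy \eqref{eq:A}, and let $\theta$ solve the linear equation
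\begin{equation}\label{eq:lin}
\partial_t\tilde\theta+\dv(\tilde b\tilde\theta)=\tilde g,\qquad\text{that is,}\quad
\theta_t(\Psi_t(x))=\theta_0(x)+\int_0^tg_r(\Psi_r(x))\dd r .
\end{equation}
Then $\|\theta_t\|_p\lesssim1$ for $2\le p\le\infty$. The vorticity created along a fluid trajectory is
\[
I(s,t,x)=\int_s^t\partial_1\theta_r(\Phi_{s,r}(x))\dd r=\sum_\lambda I_\lambda(s,t,x),
\]
where $I_\lambda$ is the same integral with $P_\lambda\theta$ in place of $\theta$. The term $I_1$ is bounded in every $L^p$, $2\le p\le\infty$.

\begin{lemma}\label{lem:block}
Let $\zeta$ solve \eqref{eq:lin}, with source $g$ or $0$, from a datum $\zeta_0\in W^\infty$ with $\|\zeta_0\|_2+\|\zeta_0\|_\infty\lesssim1$. Let $2\le p<\infty$, $\lambda\ge2$, $j\in\{0,1\}$, $y\in\RR^2$ and $s<T$. There is a random variable $\xi$, with $\|\xi\|_{L^m(\Omega)}\lesssim_m\lambda^{j-1/(2H)}$ for all $m$, such that for all $t\in[s,T]$
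\[
\Big\|\int_s^t\partial_1^jP_\lambda\zeta_r\big(\Phi_{s,r}(\cdot)-y\big)\dd r\Big\|_p\le\xi+C\lambda^{j+1-1/H}\int_s^t\|b_r\|_\infty\dd r .
\]
\end{lemma}

\begin{proof}
Let $F_r(z)\in L^p(D)$ be the function $x\mapsto\partial_1^jP_\lambda\tilde\zeta_r(\Phi_{s,r}(x)-y-z)$. The integrand is $F_r(X_r)$, and $F_r$ has its spectrum in $z$ in the required annulus. As $\Phi$ preserves the measure, $|F_r|_{L^p}\lesssim\lambda^j$. The time derivative of $F_r(z)(x)$ is
\[
\Big(\partial_1^jP_\lambda\big(\tilde g_r-\dv(\tilde b_r\tilde\zeta_r)\big)+b_r(\Phi_{s,r}(x))\cdot\nabla\partial_1^jP_\lambda\tilde\zeta_r\Big)\big(\Phi_{s,r}(x)-y-z\big),
\]
without $\tilde g$ if there is no source. Its $L^p$ norm is at most $\ell_r=C\lambda^j(1+\lambda\|b_r\|_\infty)$. Apply Lemma \ref{lem:avg}, and include the term $C\lambda^{j-1/H}T$ in $\xi$.
\end{proof}

For $j=1$ these bounds are summable in $\lambda$ exactly when $H<1/2$. For $H=1/2$ we use It\^o's formula instead. Let
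\[
\cR_\lambda=2\sigma^{-2}\partial_1\Delta^{-1}P_\lambda\qquad(\lambda\ge2).
\]
The field $G_r(z)=\cR_\lambda\tilde\theta_r(\Phi_{s,r}(x)-z)$ is adapted, smooth in $z$ and Lipschitz in $r$. Since $\frac{\sigma^2}2\Delta\cR_\lambda=\partial_1P_\lambda$, the It\^o formula for $G_r(X_r)$ reads
\begin{equation}\label{eq:ito}
\begin{aligned}
I_\lambda(s,t,x)={}&\cR_\lambda\theta_t(\Phi_{s,t}(x))-\cR_\lambda\theta_s(x)+\int_s^t\nabla\cR_\lambda\theta_r(\Phi_{s,r}(x))\cdot\mathrm dX_r\\
&-\int_s^t\Big(\cR_\lambda g_r+b_r\cdot\nabla\cR_\lambda\theta_r-\cR_\lambda\dv(b_r\theta_r)\Big)(\Phi_{s,r}(x))\dd r .
\end{aligned}
\end{equation}
The same identity holds for $I-I_1$, with $\cR=2\sigma^{-2}\partial_1\Delta^{-1}(1-P_1)$ in place of $\cR_\lambda$.

\begin{proposition}\label{prop:Lp}
Let $2\le p<\infty$. There is a random variable $\xi$ with $\EE\xi^p\lesssim1$ such that
\[
\|I(0,t,\cdot)\|_p\le\xi+C\int_0^t\|b_r\|_\infty\dd r\qquad(t\le T).
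\]
The constants do not depend on $b$.
\end{proposition}

\begin{proof}
If $H<1/2$, sum Lemma \ref{lem:block}, with $j=1$, over $\lambda$. If $H=1/2$, use \eqref{eq:ito} with $\cR$. By the Mikhlin theorem, $\cR$ and $\nabla\cR$ are bounded on $L^p$. So the boundary terms are $O(1)$ in $L^p$, and the integrand of the second line is $O(1+\|b_r\|_\infty)$ in $L^p$. For the stochastic integral $M_t(x)$, the Burkholder inequality and the invariance of the measure give
\[
\EE\sup_t\|M_t\|_p^p\le\int_D\EE\sup_t|M_t(x)|^p\dd x\lesssim\EE\int_0^T\|\nabla\cR\theta_r\|_p^p\dd r\lesssim1.\qedhere
\]
\end{proof}

\subsection{Regularity of the flow}

We now assume that the drift is H\"older in space and slow in time. Namely, for some $\alpha\in(0,1)$ and a deterministic $L$,
\begin{equation}\label{eq:slow}
\|b_t\|_{C^\alpha}\le L,\qquad\|P_\lambda\partial_tb_t\|_\infty\le L\lambda^{1-\alpha}\qquad(\lambda\ge2,\ \text{a.e. }t\le T).
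\end{equation}
In this subsection and the next, constants may depend on $\alpha$ and $L$. The following statement is the regularization of the flow known from \cite{FGP,CG}, here for a drift which may depend on the whole past of the noise.

\begin{proposition}\label{prop:flow}
Under \eqref{eq:slow}, for every $2\le m<\infty$,
\[
\sup_x\EE\sup_{t\le T}|D\Psi_t(x)|^m\lesssim1,\qquad
\sup_{t\le T}\EE\|\nabla\theta_t\|_m^m\lesssim1+\|\nabla\theta_0\|_m^m .
\]
\end{proposition}

\begin{proof}
Fix $x$. The matrix $J_t=D\Psi_t(x)$ solves $\mathrm dJ=\mathrm d\mathcal A\,J$, where $\mathcal A_t=\int_0^tDb_r(\Psi_r(x))\dd r$. Write $\mathcal A=\sum_\lambda\mathcal A^\lambda$ according to $b=\sum_\lambda P_\lambda b$.

The path $\varphi=\Psi(x)-X$ is adapted and $|\dot\varphi|\le L$. For $\lambda\ge2$ we apply Lemma \ref{lem:avg} to $F_r(z)=DP_\lambda b_r(\varphi_r+z)$. By \eqref{eq:slow} we may take $a\lesssim\lambda^{1-\alpha}$ and $\ell\lesssim\lambda^{2-\alpha}$, while $h\le\lambda^{-2}$. Together with the trivial bound, this gives
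\[
\|\mathcal A^\lambda_t-\mathcal A^\lambda_s\|_{L^m(\Omega)}\le C\sqrt m\,\min\big(\lambda^{-\alpha}|t-s|^{1/2},\ \lambda^{1-\alpha}|t-s|\big),
\]
with $C$ independent of $m$. The same bound is clear for $\lambda=1$. Summing over $\lambda$,
\[
\|\mathcal A_t-\mathcal A_s\|_{L^m(\Omega)}\le C\sqrt m\,|t-s|^{(1+\alpha)/2}.
\]
Fix $\gamma\in(\frac12,\frac{1+\alpha}2)$. By the Garsia--Rodemich--Rumsey inequality, the H\"older seminorm $[\mathcal A]_\gamma$ has Gaussian tails, uniformly in $x$.

On an interval $[s,s+\delta]$, Young's inequality gives $[J]_\gamma\le[\mathcal A]_\gamma(|J_s|+C\delta^\gamma[J]_\gamma)$. So $|J|$ at most doubles on that interval when $\delta^\gamma[\mathcal A]_\gamma$ is small enough. Hence
\[
J^*(x):=\sup_{t\le T}|J_t|\le C\exp\big(C[\mathcal A]_\gamma^{1/\gamma}\big).
\]
Since $1/\gamma<2$, the first assertion follows.

A $2\times2$ matrix of determinant one has the same norm as its inverse. Differentiating \eqref{eq:lin} therefore gives
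\[
|\nabla\theta_t(\Psi_t(x))|\le J^*(x)^2\Big(|\nabla\theta_0(x)|+\int_0^T|\nabla g_r(\Psi_r(x))|\dd r\Big).
\]
The last integral is bounded. When $D=\RR^2$ it vanishes unless $|x|\le C+\sup_r|X_r|$, an event whose probability has Gaussian decay in $x$. Take the $m$-th moment, use the Cauchy--Schwarz inequality in $\Omega$ for the term containing $g$, and integrate in $x$.
\end{proof}

\subsection{A bound along all the trajectories}

Set
\[
\eta=\min\Big(\frac1{2H}-1,\frac12\Big)\ \text{ if }H<\tfrac12,\qquad
\eta=\frac\eps6\ \text{ if }H=\tfrac12,\qquad\alpha=1-\frac\eta6 .
\]
We assume \eqref{eq:slow} with this $\alpha$. It is essential that the rate $\eta$ in the next lemma does not depend on $m$.

\begin{lemma}\label{lem:decay}
For every $4\le m<\infty$ and all $s\le t\le T$,
\[
\|I_\lambda(s,t,\cdot)\|_{L^m(\Omega\times D)}\lesssim_m\lambda^{-\eta}.
\]
\end{lemma}

\begin{proof}
We may assume $\lambda\ge2$. For $H<1/2$ this follows from Lemma \ref{lem:block} with $j=1$ and $p=m$.

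Let $H=1/2$. We estimate the terms of \eqref{eq:ito}. The operator $\cR_\lambda$ is the convolution on $\RR^2$ with $K_\lambda=\lambda K(\lambda\,\cdot)$, for a fixed Schwartz function $K$. So the terms $\cR_\lambda\theta$ and $\cR_\lambda g$ are $O(\lambda^{-1})$ in $L^m$. The commutator
\[
\big(b\cdot\nabla\cR_\lambda\theta-\cR_\lambda\dv(b\theta)\big)(x)=\int_{\RR^2}\nabla K_\lambda(y)\cdot\big(b(x)-b(x-y)\big)\,\theta(x-y)\dd y
\]
is $O(\lambda^{-\alpha})$ in $L^m$. By the Burkholder inequality, the stochastic integral is controlled once we show that
\begin{equation}\label{eq:QV}
\|V(\theta)\|_{L^{m/2}(\Omega\times D)}\lesssim\lambda^{-\eps/3},\qquad\text{where }
V(\theta)(x)=\int_s^t|\nabla\cR_\lambda\theta_r|^2(\Phi_{s,r}(x))\dd r .
\end{equation}
Let $\mu=\lambda^{1/2}$ and split $\theta=\theta^\flat+\theta^\sharp$. Here $\theta^\flat$ solves \eqref{eq:lin} from $S_\mu\theta_0$, and $\theta^\sharp$ solves it without source from $\theta_0-S_\mu\theta_0$. We have $V(\theta)\le2V(\theta^\flat)+2V(\theta^\sharp)$.

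For the first part, Proposition \ref{prop:flow} gives $\|\nabla\theta^\flat_r\|_{L^m(\Omega\times D)}\lesssim\mu$. Since $\|K_\lambda\|_{L^1}\lesssim\lambda^{-1}$,
\[
\|V(\theta^\flat)\|_{L^{m/2}(\Omega\times D)}\lesssim(\mu/\lambda)^2=\lambda^{-1}.
\]

For the second part, we use that $\zeta=(\theta^\sharp)^2$ also solves \eqref{eq:lin} without source. It is bounded, and by \eqref{eq:A}
\[
\|\zeta_r\|_1=\|\theta_0-S_\mu\theta_0\|_2^2\lesssim\mu^{-2\eps}=\lambda^{-\eps}.
\]
Since $\|\nabla K_\lambda\|_{L^1}\lesssim1$, we have $|\nabla\cR_\lambda\theta^\sharp|^2\lesssim|\nabla K_\lambda|*\zeta$. Therefore
\[
\|V(\theta^\sharp)\|_{L^{m/2}(\Omega\times D)}\lesssim\sup_y\Big\|\int_s^t\zeta_r\big(\Phi_{s,r}(\cdot)-y\big)\dd r\Big\|_{L^{m/2}(\Omega\times D)} .
\]
Choose a dyadic number $\kappa_0\ge1$ comparable to $\lambda^{\eps/3}$. By Bernstein's inequality, $S_{\kappa_0}\zeta$ contributes at most $C\kappa_0^2\lambda^{-\eps}$. By Lemma \ref{lem:block} with $j=0$ and $p=m/2$, each block $P_\kappa\zeta$ with $\kappa>\kappa_0$ contributes at most $C\kappa^{-1}$. The total is $O(\lambda^{-\eps/3})$, which proves \eqref{eq:QV}.
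\end{proof}

We cannot pass from $L^m$ to $L^\infty$ directly, because \eqref{eq:slow} gives no modulus of continuity for $\Phi$ over times of order one. It is enough, however, to control $\Phi$ over times which are a small negative power of $\lambda$.

\begin{proposition}\label{prop:sup}
The random variable
\[
\Xi=\sup_\lambda\ \lambda^{\eta/8}\sup_{t\le T,\ x\in D}|I_\lambda(0,t,x)|
\]
satisfies $\EE\,\Xi\lesssim1$.
\end{proposition}

\begin{proof}
Let $m=40/\eta$ and $\delta=\lambda^{-\eta/2}$, so that $\delta=(\lambda^{-3})^{1-\alpha}$. Let $|x-y|\le\lambda^{-3}$ and $s\le r\le t\le s+\delta$. The H\"older bound on $b$ gives
\[
|\Phi_{s,r}(x)-\Phi_{s,r}(y)|^{1-\alpha}\le|x-y|^{1-\alpha}+L\delta\le(1+L)\delta ,
\]
so the two trajectories stay at distance $O(\lambda^{-3})$. As $\|\nabla\partial_1P_\lambda\theta_r\|_\infty\lesssim\lambda^2$, it follows that $|I_\lambda(s,t,x)-I_\lambda(s,t,y)|\lesssim\delta/\lambda$. Averaging over $y$ in the ball of radius $\lambda^{-3}$ around $x$, we get
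\begin{equation}\label{eq:short}
\|I_\lambda(s,t,\cdot)\|_\infty\lesssim\lambda^{6/m}\|I_\lambda(s,t,\cdot)\|_m+\delta/\lambda\qquad(0\le t-s\le\delta).
\end{equation}

Let $\mathcal G=\lambda^{-2}\mathbb Z\cap[0,T]$, and let $U_\lambda$ be the maximum of $\|I_\lambda(s,t,\cdot)\|_m$ over $s\le t$ in $\mathcal G$. There are $O(\lambda^4)$ such pairs, so Lemma \ref{lem:decay} gives $\EE U_\lambda\lesssim\lambda^{4/m-\eta}$.

For $t\in\mathcal G$, cut $[0,t]$ into $O(1/\delta)$ intervals $[s_i,s_{i+1}]$ of length at most $\delta$ with endpoints in $\mathcal G$. By the flow property,
\[
I_\lambda(0,t,x)=\sum_iI_\lambda\big(s_i,s_{i+1},\Phi_{0,s_i}(x)\big).
\]
We apply \eqref{eq:short} to each term. Times outside $\mathcal G$ cost $O(\lambda^{-1})$, because $|\partial_tI_\lambda|\lesssim\lambda$. Thus
\[
\EE\sup_{t,x}|I_\lambda(0,t,x)|\lesssim\lambda^{\eta/2+6/m}\,\EE U_\lambda+\lambda^{-1}\lesssim\lambda^{-\eta/4}.
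\]
Multiply by $\lambda^{\eta/8}$ and sum over $\lambda$.
\end{proof}

\subsection{Global smooth solutions}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Let $\tau_R$ be the first time at which $\int_0^t\|\nabla u_r\|_\infty\dd r=R$, and $\tau_R=T$ if there is no such time. By Proposition \ref{prop:local}, the solution exists on $[0,\tau_R]$, with deterministic bounds in every $W^s$.

For any stopping time $\tau\le\tau_R$, the drift $b_t=u_{t\wedge\tau}$ is thus of the kind considered above. The corresponding solution of \eqref{eq:lin} is the temperature up to time $\tau$. By \eqref{eq:vort},
\begin{equation}\label{eq:lag}
\omega_t(\Phi_{0,t}(x))=\omega_0(x)+\int_0^t\curl f_r(\Phi_{0,r}(x))\dd r+I(0,t,x)\qquad(t\le\tau).
\end{equation}
The energy identity gives $\|u_t\|_2\lesssim1$. No constant below depends on $R$.

\emph{Step 1: Lebesgue norms.} Let $p=12/\eta$, so that $\alpha=1-2/p$, and let $N_t=\|\omega_t\|_2+\|\omega_t\|_p$. By \eqref{eq:BS}, $\|u_t\|_{C^\alpha}\lesssim1+N_t$. Take $\tau=\tau_R$ and apply Proposition \ref{prop:Lp} with the exponents $2$ and $p$. Then \eqref{eq:lag} yields
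\[
N_t\le C+\xi+C\int_0^tN_r\dd r\qquad(t\le\tau_R),\qquad\EE\xi\lesssim1 .
\]
By Gronwall's lemma, $\EE\sup_{t\le\tau_R}N_t\lesssim1$.

\emph{Step 2: bounded vorticity.} Fix $\delta>0$. Let $\tau=\tau_R\wedge\inf\{t:N_t\ge M\}$. By Step 1, we can choose $M>N_0$, depending on the data only through $A$, so that $\PP(\tau<\tau_R)\le\delta/2$.

The drift $b_t=u_{t\wedge\tau}$ satisfies \eqref{eq:slow} with $L$ depending on $M$. Indeed $\partial_tb_t=0$ for $t>\tau$, while for $t<\tau$ and $\lambda\ge2$ the momentum equation gives
\[
\|P_\lambda\partial_tu_t\|_\infty\lesssim\|\theta_t\|_\infty+\|f_t\|_\infty+\lambda^{1-\alpha}\|u_t\otimes u_t\|_{C^\alpha}\lesssim\lambda^{1-\alpha}(1+M)^2 .
\]
By Proposition \ref{prop:sup} there is $M'$ such that $\PP(\Xi>M')\le\delta/2$. The event
\[
\Omega_R=\{\tau=\tau_R,\ \Xi\le M'\}
\]
has probability at least $1-\delta$. On $\Omega_R$, \eqref{eq:lag} gives
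\begin{equation}\label{eq:bdd}
\sup_{t\le\tau_R}\big(\|\omega_t\|_2+\|\omega_t\|_\infty\big)\le M+C+M'\sum_\lambda\lambda^{-\eta/8}.
\end{equation}

\emph{Step 3: Lipschitz velocity.} We work on $\Omega_R$ and with $t\le\tau_R$. Constants now depend on $M$ and $M'$. By \eqref{eq:bdd}, $u$ is log-Lipschitz with a deterministic constant. So there is a deterministic $\nu\in(0,1)$ such that
\[
|\Phi_{0,t}^{\pm1}(x)-\Phi_{0,t}^{\pm1}(y)|\lesssim|x-y|^\nu\qquad(|x-y|\le1).
\]
For such $x$ and $y$,
\[
|I_\lambda(0,t,x)-I_\lambda(0,t,y)|\lesssim\min\big(\lambda^{-\eta/8},\lambda^2|x-y|^\nu\big)\le\lambda^{-\eta/32}|x-y|^{\nu\eta/32}.
\]
Summing over $\lambda$ shows that $I(0,t,\cdot)$ is H\"older continuous. By \eqref{eq:lag} and the bound on $\Phi_{0,t}^{-1}$, the vorticity is bounded in $C^{\beta'}$ for some $\beta'>0$. By \eqref{eq:BS},
\[
\sup_{t\le\tau_R}\|\nabla u_t\|_\infty\le M''\quad\text{on }\Omega_R ,
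\]
where $M''$ depends on $\delta$, $A$, $\beta$ and $\|\omega_0\|_{C^\beta}$, but not on $R$.

Finally choose $R>TM''$. Then $\tau_R=T$ on $\Omega_R$. So with probability at least $1-\delta$ the solution exists on $[0,T]$ and satisfies the announced bounds. As $\delta$ is arbitrary, the theorem follows.
\end{proof}

\section{Uniqueness of solutions}\label{sec:unique}

We compare a Yudovich solution $(u,\theta)$ with an admissible weak solution $(u',\theta')$, for the same path and the same forces. Set
\[
w=u'-u,\qquad\vartheta=\theta'-\theta,\qquad Y_t=\|w_t\|_2^2+\|\vartheta_t\|_{W^{-1}}^2 .
\]
Because the temperatures are merely bounded, their difference can only be estimated in $W^{-1}$. The work $\langle w,\vartheta e_2\rangle$ of the buoyancy is then one derivative beyond the control of $Y$. The noise recovers this derivative. By Parseval's identity,
\begin{equation}\label{eq:work}
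\langle w_r,\vartheta_re_2\rangle=\int e^{-ik\cdot X_r}Z_r(k)\dd k,\qquad
Z_r(k)=\overline{\widehat{w_r\cdot e_2}(k)}\ \widehat{\tilde\vartheta_r}(k).
\end{equation}
The functions $w$ and $\tilde\vartheta$ are Lipschitz in time with values in $W^{-1}$. We can thus choose a jointly measurable version of $Z$ which is absolutely continuous in time for almost every $k$, and adapted when the solutions are.

\subsection{The fundamental lemma}

Let $\tau_L$ be the infimum of the times at which one of $u,\omega,\theta,u',\theta'$ has norm larger than $L$ in $L^2\cap L^\infty$, and $\tau_L=T$ if there is no such time. We take $L$ larger than the initial norms. By weak continuity, all these norms are at most $L$ on the closed interval $[0,\tau_L]$. We also use the function
\[
\Lambda(y)=y\log(e+1/y),\qquad\Lambda(0)=0,
\]
which is increasing and concave, and satisfies $\Lambda(y)\ge y$.

\begin{lemma}\label{lem:fund}
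Let $X$ be any continuous path. There is $C$, depending only on $L$, such that
\begin{gather}
Y_t\le Y_0+C\int_0^t\Lambda(Y_r)\dd r+2\int_0^t\langle w_r,\vartheta_re_2\rangle\dd r\qquad(t\le\tau_L),\label{eq:rel}\\
\int\jk^{-2}\big(\jk|Z_r(k)|+|\partial_rZ_r(k)|\big)\dd k\le CY_r\qquad(\text{a.e. }r\le\tau_L).\label{eq:Z}
\end{gather}
Moreover $\int\jk^{-2}|Z_0(k)|\dd k\le Y_0$.
\end{lemma}

\begin{proof}
The field $u$ is bounded in $W^1$ and Lipschitz in $L^2$, while $u'$ is bounded in $L^2$ and Lipschitz in $W^{-1}$. So $\langle u,u'\rangle$ may be differentiated by the product rule. Combining the result with \eqref{eq:energy} for $u$ and for $u'$ gives
\[
\|w_t\|_2^2\le\|w_0\|_2^2-2\int_0^t\!\!\int_D(w\cdot\nabla u)\cdot w\dd x\dd r+2\int_0^t\langle w,\vartheta e_2\rangle\dd r .
\]
The differences satisfy
\begin{equation}\label{eq:diff}
\partial_tw=\Pi\big(\vartheta e_2-\dv(u\otimes w+w\otimes u')\big),\qquad
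\partial_t\tilde\vartheta=-\dv(\tilde u\tilde\vartheta+\tilde w\tilde\theta').
\end{equation}
Let $\phi=(1-\Delta)^{-1}\vartheta\in W^2$. Translations preserve the norm of $W^{-1}$ and $\dv u=0$, so
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|\vartheta\|_{W^{-1}}^2=\int_D(u\vartheta+w\theta')\cdot\nabla\phi
=\int_D(\nabla\phi\cdot\nabla u)\cdot\nabla\phi+\int_D\theta'\,w\cdot\nabla\phi .
\]
The last term is at most $LY$.

The pair $\mathcal V=(w,\nabla\phi)$ satisfies $\|\mathcal V\|_2^2\le Y$. Also $\|\mathcal V\|_\infty\lesssim L$, since the kernel of $\nabla(1-\Delta)^{-1}$ is integrable. For $q\ge2$, H\"older's inequality and \eqref{eq:BS} give
\[
\int_D|\nabla u|\,|\mathcal V|^2\le\|\nabla u\|_q\,\|\mathcal V\|_2^{2-2/q}\,\|\mathcal V\|_\infty^{2/q}\le Cq\,Y^{1-1/q}.
\]
With $q=1+\log(e+1/Y)$ this is at most $C\Lambda(Y)$. We have proved \eqref{eq:rel}.

By the Cauchy--Schwarz inequality in $k$, the left-hand side of \eqref{eq:Z} is at most
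\[
\|w\|_2\|\vartheta\|_{W^{-1}}+\|\partial_tw\|_{W^{-1}}\|\vartheta\|_{W^{-1}}+\|w\|_2\|\partial_t\tilde\vartheta\|_{W^{-2}} .
\]
From \eqref{eq:diff} we get
\[
\|\partial_tw\|_{W^{-1}}\le\|\vartheta\|_{W^{-1}}+2L\|w\|_2,\qquad
\|\partial_t\tilde\vartheta\|_{W^{-2}}\le\|u\vartheta\|_{W^{-1}}+L\|w\|_2 .
\]
Since $W^1\subset L^4$, multiplication by $u$ is bounded on $W^1$, with norm $\lesssim\|u\|_\infty+\|\nabla u\|_4\lesssim L$. By duality it is bounded on $W^{-1}$. This proves \eqref{eq:Z}. The bound on $Z_0$ is again the Cauchy--Schwarz inequality.
\end{proof}

We shall use Osgood's lemma \cite[Lemma 3.4]{BCD} in the following form. Let $y$ be a nonnegative measurable function on $[0,T]$, bounded by $C$, and let $a\in[0,1]$. Then
\begin{equation}\label{eq:osgood}
y(t)\le Ca+C\int_0^t\Lambda(y(r))\dd r\quad(t\le T)\qquad\Longrightarrow\qquad y(t)\le C'a^{c}\quad(t\le T),
\end{equation}
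where $C'$ and $c>0$ depend only on $C$ and $T$.

\subsection{Regularization by noise}

\subsubsection{General $\rho$-irregular paths}

\begin{theorem}\label{thm:pathwise}
Let $X$ be $\rho$-irregular with $\rho\ge3/2$. If \eqref{eq:B} has a Yudovich solution, it is the only admissible weak solution with the same data. This applies to almost every path of $\sigma B^H$ when $H<1/3$.
\end{theorem}

\begin{proof}
Choose $L$ so large that $\tau_L=T$. We have $Y_0=0$. By \eqref{eq:work}, Lemma \ref{lem:mode}(1) and \eqref{eq:Z}, the last term of \eqref{eq:rel} is at most $C\int_0^tY_r\dd r$. Hence $Y=0$ by \eqref{eq:osgood}.
\end{proof}

\subsubsection{Fractional Brownian motion}

\begin{theorem}\label{thm:unique}
Let $X=\sigma B^H$ with $H\le1/2$. Let $(u,\theta)$ be an adapted Yudovich solution and $(u',\theta')$ an adapted admissible weak solution, with deterministic data such that $Y_0\le1$. There are $C_L$ and $c_L>0$, depending only on $L,T,H,\sigma$, such that
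\begin{equation}\label{eq:stab}
\sup_{t\le T}\EE\,Y_{t\wedge\tau_L}\le C_LY_0^{c_L}.
\end{equation}
If the data are the same, the two solutions coincide almost surely.
\end{theorem}

\begin{proof}
The norms which define $\tau_L$ are progressively measurable, so $\tau_L$ is a stopping time. Apply Lemma \ref{lem:mode}(2) to $Z(k)$ and to $t\wedge\tau_L$, and integrate in $k$. By \eqref{eq:work} and \eqref{eq:Z},
\[
\Big|\EE\int_0^{t\wedge\tau_L}\langle w_r,\vartheta_re_2\rangle\dd r\Big|\le CY_0+C\,\EE\int_0^{t\wedge\tau_L}Y_r\dd r .
\]
Fubini's theorem applies because $w$ and $\vartheta$ are bounded in $L^2$ up to $\tau_L$.

Let $y(t)=\EE Y_{t\wedge\tau_L}$. Evaluate \eqref{eq:rel} at $t\wedge\tau_L$, take the expectation and use the concavity of $\Lambda$. This gives
\[
y(t)\le CY_0+C\int_0^t\Lambda(y(r))\dd r ,
\]
and \eqref{eq:stab} follows from \eqref{eq:osgood}. Almost surely $\tau_L=T$ for $L$ large. So if $Y_0=0$, the solutions agree almost surely at each fixed time, and then at all times by weak continuity.
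\end{proof}

\subsection{Solutions with non-smooth data}\label{sub:rough}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Let $(u^n,\theta^n)$ be the smooth solution of Theorem \ref{thm:smooth} with data $(S_nu_0,S_n\theta_0)$. It is adapted to $X$. These data satisfy \eqref{eq:A} with $CA$ in place of $A$, and converge in $L^2$. The norms $\|u^n_t\|_2$, $\|\theta^n_t\|_2$ and $\|\theta^n_t\|_\infty$ are bounded by a deterministic constant. By Theorem \ref{thm:smooth}, the random variables
\[
\mathcal N_n=\sup_{t\le T}\big(\|\omega^n_t\|_2+\|\omega^n_t\|_\infty\big)
\]
are tight, and by \eqref{eq:BS} they control $\|u_t^n\|_\infty$.

Apply Theorem \ref{thm:unique} to the solutions of indices $n$ and $n'$, both large. Since $Y$ is bounded by a deterministic constant,
\[
\sup_{t\le T}\EE Y_t\le C_LY_0^{c_L}+C\,\PP(\tau_L<T).
\]
The last probability tends to $0$ as $L\to\infty$, uniformly in $n$ and $n'$. Letting first $n,n'\to\infty$ and then $L\to\infty$, we see that $(u^n,\theta^n)$ is a Cauchy sequence in $L^2(\Omega\times[0,T];L^2\times W^{-1})$. Along a deterministic subsequence, it converges almost surely in $L^2([0,T];L^2\times W^{-1})$ to a limit $(u,\theta)$.

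By tightness and Fatou's lemma, $\liminf\mathcal N_n<\infty$ almost surely along this subsequence. Fix a path for which both properties hold, and extract a further subsequence along which $\mathcal N_n$ is bounded. Then $(u^n,\tilde\theta^n)$ is uniformly Lipschitz in time with values in $W^{-1}$, so it converges in $W^{-1}$ uniformly in time. The limit inherits the bounds on $u^n$, $\omega^n$ and $\theta^n$.

As $u^n$ converges strongly in $L^2([0,T]\times D)$ and $\theta^n$ converges weakly, we can pass to the limit in $u^n\otimes u^n$ and in $\tilde u^n\tilde\theta^n$. Thus $(u,\theta)$ is a Yudovich solution. Its restriction to $[0,t]$ is an almost sure limit of functions of $X|_{[0,t]}$, and it is weakly continuous. So it is adapted to $X$.

If $\omega_0\in C^\beta$, the functions $S_n\omega_0$ are bounded in $C^\beta$. By Theorem \ref{thm:smooth}, the variables $\sup_t\|\nabla u^n_t\|_\infty$ are then tight. If the data belong to $C^{j,\beta}$ with $j\ge1$, or to $W^s$ with $s>2$, then $\omega_0$ is H\"older continuous. By Proposition \ref{prop:local}, the corresponding norms of $(u^n,\theta^n)$ on $[0,T]$ are tight as well. Adding these quantities to $\mathcal N_n$ in the argument above shows that they are almost surely finite for the limit.
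\end{proof}

Theorems \ref{thm:exist}, \ref{thm:pathwise} and \ref{thm:unique} together prove Theorem \ref{thm:main}.

\appendix

\section{Shear flows and the case $H>1/2$}\label{app}

Let $D=\TT^2$, $f=g=0$ and $u_0=0$, and let $\theta_0$ be a bounded function of $x_1$ alone. For every continuous path,
\begin{equation}\label{eq:shear}
\theta_t(x)=\theta_0(x_1-X^1_t),\qquad u_t(x)=\Big(0,\int_0^t\theta_0(x_1-X_r^1)\dd r\Big)
\end{equation}
is an admissible weak solution.

Take for instance $\theta_0=\operatorname{sign}(\sin x_1)$. If $X=0$, two vortex sheets appear at once. If $X=\sigma B^H$, the vorticity is a difference of two local times of $X^1$ on the circle, up to a constant factor. The next statement shows that the range of Hurst parameters in the bound of Theorem \ref{thm:smooth} cannot be enlarged.

\begin{proposition}
Let $X=\sigma B^H$ with $H>1/2$, let $0<\eps<1-\frac1{2H}$, and let
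\[
\theta_0=\sum_{j\ge1}2^{-j\eps}\cos(2^jx_1)\in C^\eps .
\]
For each $t>0$, with positive probability the vorticity of \eqref{eq:shear} at time $t$ is not a finite measure. Moreover, the smooth solutions issued from the partial sums of $\theta_0$ have data bounded in $C^\eps$, but the variables $\|\omega_t\|_\infty$ are not tight.
\end{proposition}

\begin{proof}
Let $G_\lambda=\int_0^te^{-i\lambda X^1_r}\dd r$. For $\lambda\ge2$,
\[
\EE|G_\lambda|^2=\int_0^t\!\!\int_0^te^{-\lambda^2\sigma^2|r-r'|^{2H}/2}\dd r\dd r'\gtrsim_t\lambda^{-1/H}.
\]
Lemma \ref{lem:avg}, applied to $F(z)=(\cos\lambda z_1,\sin\lambda z_1)$, gives $\EE|G_\lambda|^4\lesssim\lambda^{-2/H}$. By the Paley--Zygmund inequality there is $c>0$ such that
\[
\PP\big(|G_\lambda|\ge c\lambda^{-1/(2H)}\big)\ge c\qquad\text{for all }\lambda\ge2 .
\]
The Fourier coefficient of $\omega_t$ at the frequency $(\lambda,0)$, with $\lambda=2^j$, has modulus $\frac12\lambda^{1-\eps}|G_\lambda|$. With probability at least $c$, it is therefore at least $\frac c2\lambda^{1-\eps-1/(2H)}$, which tends to infinity. This proves the second assertion. By the reverse Fatou lemma, with probability at least $c$ the lower bound holds for infinitely many $j$. This proves the first one.
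\end{proof}

\end{document}
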